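# A minimax principle for fibers: Gromov's waist conjecture and the sharp point selection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gromov's conjecture that the waist of the sphere theorem holds on every closed Riemannian manifold of sectional curvature at least 1. We also prove the conjecture of Bukh, Matoušek and Nivasch on the optimal constant in Bárány's point selection theorem, in every dimension and for arbitrary continuous maps. Finally, we show that isotropic convex bodies satisfy a dimension-free waist inequality in each fixed codimension. All three results come from one elementary minimax principle.

## 1. Results

A waist inequality says that every continuous map to a $k$-dimensional space has a large fiber. Throughout, $k\ge1$ and $Y$ is a finite simplicial complex of dimension at most $k$, embedded in some $\mathbb R^\ell$. Our domains are compact, so maps to $\mathbb R^k$ are included by taking $Y$ to be a large cube. We write $F+r$ for the closed $r$-neighborhood of a set $F$.

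### Positively curved manifolds

**Theorem A.** *Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ with sectional curvature at least $1$. Let $k<n$ and let $f:M\to Y$ be continuous. Then there is $y\in Y$ such that*
$$
\frac{\operatorname{vol}(f^{-1}(y)+r)}{\operatorname{vol}M}\ \ge\ \frac{\operatorname{vol}(S^{n-k}+r)}{\operatorname{vol}S^n}\qquad\text{for all }r>0,
$$
*where $S^{n-k}$ is an equator of the unit sphere $S^n$. The same holds for $k=n$ and maps to $\mathbb R^n$.*

For maps to $\mathbb R^k$ this is a conjecture of Gromov [G03], recorded as Conjecture 2.1 in [Me2]. The following cases were known.

- For $k=1$ it follows from the Lévy–Gromov isoperimetric inequality.
- For $M=S^n$ it is Gromov's waist of the sphere theorem [G03, Me1], extended to manifold targets by Karasev and Volovikov [KV]. This passes to quotients such as $\mathbb RP^n$ and $\mathbb CP^n$ [AHK].
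- For smooth maps, Memarian [Me2] obtained the limiting case $r\to0$ from Almgren–Pitts theory and the Heintze–Karcher inequality.

The proof in [G03, Me1] cuts the sphere by hyperplanes, which have no counterpart in a general manifold. Our proof uses no such partition.

Polyhedral targets appear to be new even for the round sphere; compare [AHK, §2]. Akopyan and Karasev [AK] deduced the sharp waist of the Euclidean ball from that of the sphere, so their theorem now also holds for polyhedral targets.

### The simplex

**Theorem B.** *Let $\Delta$ be a simplex with $N\ge k+1$ vertices and let $f:\Delta\to Y$ be continuous. Then some point of $Y$ lies in the images of at least*
$$\left(\frac N{k+1}\right)^{k+1}$$
*closed $k$-dimensional faces of $\Delta$.*

Let $c_k$ be the largest constant such that, for any $N$ points in general position in $\mathbb R^k$, some point lies in $(c_k-o(1))\binom N{k+1}$ of the simplices they span. Let $c_k^{\rm top}\le c_k$ be the corresponding constant for continuous maps $\Delta\to\mathbb R^k$.

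Boros and Füredi [BF] proved $c_2\ge 2/9$, and Bárány [B] proved $c_k\ge(k+1)^{-k}$. Gromov [G10] treated the problem as a waist inequality and proved
$$c_k^{\rm top}\ge \frac{2k}{(k+1)\,(k+1)!}.$$
This was improved slightly in [MW, KMS], but the lower bounds remained of order $e^{-\Theta(k\log k)}$.

Bukh, Matoušek and Nivasch [BMN, Theorem 1.3] constructed $N$-point sets for which no point lies in more than $(N/(k+1))^{k+1}+O(N^k)$ simplices. They conjectured that this is optimal. Theorem B proves their conjecture, which was open for all $k\ge3$, and gives
$$c_k=c_k^{\rm top}=\frac{(k+1)!}{(k+1)^{k+1}}.$$

### Convex bodies

A convex body is *isotropic* if it has volume one, barycenter $0$ and scalar covariance matrix. The lower Minkowski content of $F\subset\mathbb R^n$ is
$$\underline{\mathcal M}_{n-k}(F)=\liminf_{r\to0}\frac{\operatorname{vol}(F+r)}{v_kr^k},$$
where $v_k$ is the volume of the unit $k$-ball.

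**Theorem C.** *There are universal constants $c,C>0$ with the following property. If $K\subset\mathbb R^n$ is isotropic and $k\le n$, then every continuous $f:K\to Y$ has a fiber $F$ with*
$$\operatorname{vol}(K\cap(F+r))\ge\frac18\Big(\frac r{Ck}\Big)^k\qquad\text{for }0<r\le Ck .$$
*In particular, $\underline{\mathcal M}_{n-k}(F)\ge(c/\sqrt k)^k$.*

Klartag [K] proved the bound $c^{n-k}$ for a suitable volume-one linear image of any convex body, and asked whether $c^k$ is possible. The case $k=1$ is the Kannan–Lovász–Simonovits (KLS) conjecture. It was recently proved by Bizeul, Klartag and Lehec [BKL], building on Song and Zhang [SZ]; see also [BK]. We know of no earlier dimension-free bound for general convex bodies when $k\ge2$.

Theorem C uses the KLS theorem as an input. It does not reach $c^k$, and that question remains open. Theorems A and B use only classical results.

## 2. The minimax principle

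In this section $\nabla$ and $\nabla^2$ act on the variable $z\in M$.

**Proposition 1.** *Let $M$ be a closed manifold and let $H(z,t,y)$ be a smooth function on $M\times[0,T]\times\mathbb R^\ell$. Assume:*

$(*)$ *At every point of $M\times[0,T]\times Y$ where $\nabla H=0$ and $\partial_tH\le0$, the Hessian $\nabla^2H$ has at least $k+1$ positive eigenvalues.*

*Then every continuous $f:M\to Y$ satisfies*
$$\max_{z\in M}H(z,T,f(z))\ \ge\ \max_{z\in M}\,\min_{y\in Y}H(z,0,y).$$

The proof combines the Lefschetz fixed point theorem with a familiar idea from Morse theory: a $k$-parameter family can be pushed past critical points of index greater than $k$.

*Proof.* Condition $(*)$ does not depend on a metric. Embed $M$ in some $\mathbb R^D$ and use the induced metric. Put $g=\nabla H$ and $B=\nabla^2H$, and extend $B$ by zero on the normal space.

Let $\lambda$ be the $(k+1)$-st largest eigenvalue of $B$ if that eigenvalue exists and is positive, and let $\lambda=0$ otherwise. By $(*)$, the continuous function $|g|^2+\lambda^3/4$ is positive on the compact subset $\{\partial_tH\le0\}$ of $M\times[0,T]\times Y$. So there is $A>0$ with
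$$A\big(|g|^2+\lambda^3/4\big)+\partial_tH\ge0\quad\text{on }M\times[0,T]\times Y.\tag{1}$$

Let $\Pi=(B-\frac\lambda2I)_+$ be the positive part of the symmetric matrix $B-\frac\lambda2I$. The functions $g,\lambda,\Pi$ are Lipschitz. Where $\lambda>0$, the matrix $\Pi$ has $k+1$ eigenvalues that are at least $\lambda/2$. Moreover, every unit vector $v$ in its range is tangent to $M$ and satisfies $B(v,v)\ge\lambda/2$.

**Claim.** There is a constant $C$ such that for all small $\delta>0$, all $t\le T-\delta$ and every Lipschitz $s:Y\to M$, there is a Lipschitz map $s'$ homotopic to $s$ with
$$H(s'(y),t+\delta,y)\ge H(s(y),t,y)-C\delta^{3/2}\quad\text{for all }y\in Y.$$

To prove the claim, evaluate $g,B,\lambda,\Pi$ at $(s(y),t,y)$, so that they become Lipschitz functions of $y$. We first show that almost every $a$ in the unit ball of $\mathbb R^D$ satisfies
$$\Pi(y)(g(y)+a)\ne0\quad\text{whenever }\lambda(y)>0.\tag{2}$$

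Fix an integer $j\ge1$. Since $\dim Y\le k$, the set $\{\lambda\ge1/j\}$ is a union of $O(\rho^{-k})$ pieces of diameter at most $\rho$. Choose a point $y_0$ in one piece. If (2) fails anywhere on that piece, then $|\Pi(y_0)(g(y_0)+a)|=O(\rho)$. This confines $a$ to a set of volume $O(\rho^{k+1})$. Summing over the pieces and letting $\rho\to0$ shows that the exceptional $a$ form a null set. Now take the union over $j$.

Put $\varepsilon=\sqrt{A\delta}$ and choose $a$ satisfying (2) with $|a|\le\varepsilon^2$. On $\{\lambda>0\}$ define
$$v=\frac{\Pi(g+a)}{|\Pi(g+a)|}.$$
The product $\lambda v$, extended by zero, is continuous on $Y$. Since $\Pi$ is positive semidefinite, $\langle g+a,v\rangle\ge0$, and so $\langle g,v\rangle\ge-\varepsilon^2$. Set
$$s'(y)=\exp_{s(y)}\big(\varepsilon\lambda v+\varepsilon^2g\big).$$
Taylor's formula, with error terms depending only on $H$ and $M$, gives
$$
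\begin{aligned}
H(s'(y),t+\delta,y)-H(s(y),t,y)
&=\varepsilon\lambda\langle g,v\rangle+\varepsilon^2|g|^2+\tfrac12\varepsilon^2\lambda^2B(v,v)+\delta\,\partial_tH+O(\varepsilon^3)\\
&\ge\delta\big[A(|g|^2+\lambda^3/4)+\partial_tH\big]-O(\varepsilon^3).
\end{aligned}
$$
The bracket is nonnegative by (1). The map $s'$ is continuous and homotopic to $s$. Replacing it by a sufficiently close Lipschitz map proves the claim.

Now start from a constant map $s\equiv z_0$ and apply the claim $T/\delta$ times, with $T/\delta$ a large integer. We obtain a null-homotopic map $s:Y\to M$ with
$$H(s(y),T,y)\ge H(z_0,0,y)-CT\sqrt\delta\quad\text{for all }y.$$
The map $f\circ s:Y\to Y$ is null-homotopic. Its Lefschetz number is therefore $1$, and it has a fixed point $y$. For $z=s(y)$ we have $f(z)=y$, so
$$H(z,T,f(z))\ge\min_{y'}H(z_0,0,y')-CT\sqrt\delta.$$
Let $\delta\to0$ and maximize over $z_0$. ∎

## 3. Proof of Theorem B

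We apply Proposition 1 to the generating polynomial of the faces that cover $y$. This is a hypergraph Lagrangian, in the tradition of Motzkin and Straus [MS]. Below, $S$ ranges over sets of $k+1$ indices.

**Lemma 2.** *Let $q(x)=\sum_Sw_S\prod_{i\in S}x_i$ be a polynomial in $d\ge k+2$ variables with all $w_S>0$. At every point with positive coordinates, the Hessian of $\log q$ has at least $k+2$ negative eigenvalues.*

*Proof.* Choose a random set $S$ with probability $w_S\prod_{i\in S}x_i/q(x)$. Let $p_i=\mathbb P(i\in S)>0$, and let $\Sigma$ be the covariance matrix of the indicator vector of $S$. Differentiation gives
$$x_ix_j\,\partial_i\partial_j\log q=\Sigma_{ij}-\delta_{ij}p_i.$$
So the Hessian is congruent to $R-I$, where $R_{ij}=\Sigma_{ij}/\sqrt{p_ip_j}$. The matrix $R$ is positive semidefinite, and
$$\operatorname{tr}R=\sum_i(1-p_i)=d-k-1.$$

A vector $a$ lies in $\ker\Sigma$ exactly when $\sum_{i\in S}a_i$ is the same for all $S$. Since $d\ge k+2$, this forces $a$ to be constant. Hence $\dim\ker R=1$.

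Suppose that $d-k-1$ eigenvalues of $R$ were at least $1$. They would exhaust the trace, so the remaining $k+1\ge2$ eigenvalues would vanish. This is impossible. Therefore at least $k+2$ eigenvalues of $R$ are less than $1$. ∎

**Lemma 3.** *If $x_i\in[0,1]$ and $\sum_i x_i\ge j$ for an integer $j\ge0$, then the elementary symmetric polynomial satisfies $e_j(x)\ge1$.*

*Proof.* The case $j=0$ is trivial. By induction,
$$j\,e_j(x)=\sum_ix_i\,e_{j-1}\big((x_l)_{l\ne i}\big)\ge\sum_ix_i\ge j.\qquad∎$$

*Proof of Theorem B.* The case $N=k+1$ is trivial, so let $N\ge k+2$. Write $\Delta_S$ for the face with vertex set $S$. Let $W$ be the largest number of sets $f(\Delta_S)$ with a common point. Fix $0<\eta<1/(k+3)$.

**The weights.** By compactness, any $W+1$ of the sets $f(\Delta_S)$ still have empty intersection after being replaced by small neighborhoods. Take bump functions supported in these neighborhoods and add a small positive constant. This gives smooth functions $w_S>0$ on $\mathbb R^\ell$ with
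$$w_S\ge1\text{ on }f(\Delta_S),\qquad\sum_Sw_S\le W+\eta.$$
Put $q_y(x)=\sum_Sw_S(y)\prod_{i\in S}x_i$.

**The manifold.** For $z\in(\mathbb R/2\pi\mathbb Z)^N$ write $x_i=\sin^2z_i$, and let
$$M=\Big\{z:\ \sum_ix_i=k+1+\eta\Big\}.$$
The critical values of $\sum_i\sin^2z_i$ are integers, so $M$ is a closed manifold. At every point of $M$, at least $k+2$ of the $x_i$ are positive. In particular, $q_0=\min_{M\times Y}q_y(x)$ is positive.

At a point of $M$ where all $x_i$ are equal, we have for every $y$
$$q_y(x)\le\Lambda:=(W+\eta)\Big(\frac{k+1+\eta}N\Big)^{k+1}.\tag{3}$$

**The function.** Choose $T>0$ with
$$\log q_0+T\eta/2>\log\Lambda+\eta.$$
Then choose an even integer $p$ with $N^{1/p}-1\le\eta/T$, so that $\|x\|_p\le\|x\|_\infty+\eta/T$ on $M$. Define
$$H(z,t,y)=-\log q_y(x)+t\,(\|x\|_p-1).$$

We check $(*)$. Suppose that $\nabla H=0$ and $\partial_tH\le0$. Then $\|x\|_p\le1$. At least two coordinates are positive, so all $x_i<1$.

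Let $J=\{i:x_i>0\}$, so that $|J|\ge k+2$. Freeze the $z_i$ with $i\notin J$. For $i\in J$, the map $z_i\mapsto x_i$ is a local diffeomorphism. We thus obtain a submanifold of $M$ parametrized by an open subset of the hyperplane $\sum_{i\in J}x_i=k+1+\eta$ in $\mathbb R^J$.

By Lemma 2 and the convexity of $\|x\|_p$, the Hessian of $H$ on $\mathbb R^J$ has at least $k+2$ positive eigenvalues. Its restriction to the hyperplane has at least $k+1$. At a critical point the Hessian is independent of coordinates, so $(*)$ holds.

**The map.** By the Tietze extension theorem there is a continuous $\pi:M\to\Delta$ whose barycentric coordinates are proportional to $(x_i-1+\eta)_+$ wherever $\|x\|_\infty\ge1-\eta/2$.

Apply Proposition 1 to $f\circ\pi$ and use (3). We obtain $z\in M$ such that $y=f(\pi(z))$ satisfies $H(z,T,y)\ge-\log\Lambda$. Hence
$$\log q_y(x)+T(1-\|x\|_\infty)\le\log\Lambda+\eta.$$
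By the choice of $T$, and since $\|x\|_\infty\le 1$,
$$\|x\|_\infty>1-\eta/2\qquad\text{and}\qquad q_y(x)\le e^\eta\Lambda.\tag{4}$$

**Conclusion.** Let $I=\{i:x_i>1-\eta\}$. By (4), $\pi(z)$ lies in the face spanned by $I$. Also $|I|\le k+1$, because $(k+2)(1-\eta)>k+1+\eta$.

Every $S\supset I$ therefore has $y\in f(\Delta_S)$, and so $w_S(y)\ge1$. Since $\sum_{i\notin I}x_i\ge k+1-|I|$, Lemma 3 gives
$$q_y(x)\ge\Big(\prod_{i\in I}x_i\Big)\,e_{k+1-|I|}\big((x_i)_{i\notin I}\big)\ge(1-\eta)^{k+1}.$$
With (4), this yields $(1-\eta)^{k+1}\le e^\eta\Lambda$. Letting $\eta\to0$ gives $W\ge(N/(k+1))^{k+1}$. ∎

## 4. Some fiber survives mean curvature flow forever

Let $M$ be a closed connected Riemannian $n$-manifold, let $k\le n$, and put $m=n-k$. Let $G$ be the compact bundle of pairs $(z,E)$, where $E\subset T_zM$ is an $m$-dimensional subspace. For a smooth function $h(z,t)$ define
$$\mathcal Lh(z,E,t)=\operatorname{tr}_E\nabla^2h-\partial_th.$$

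An **immortal flow** is a closed set $X\subset M\times[0,\infty)$ whose time slices $X_t$ are all nonempty and which has the following property.

**(MP)** If $\varphi$ is smooth near $(z,s)\in X$, with $s>0$, and $\varphi|_X$ has a local maximum at $(z,s)$, then there is an $m$-plane $E\perp\nabla\varphi(z,s)$ with $\mathcal L\varphi(z,E,s)\le0$.

This is a weak form of $m$-dimensional mean curvature flow, in the spirit of Ambrosio and Soner [AS]. The duality argument below is motivated by its stochastic interpretation [ST]. We use no results from either paper.

**Proposition 4.** *For every continuous $f:M\to Y$ there are $y\in Y$ and an immortal flow $X$ with $X_0\subset f^{-1}(y)$.*

*Proof.* **Step 1: a fiber without a barrier.** Fix $T>0$. A *barrier* for a closed set $F\subset M$ is a smooth function $h$ on $M\times[0,T]$ with
$$h(\cdot,0)<0\text{ on }F,\qquad h(\cdot,T)>0\text{ on }M,\qquad\mathcal Lh>0\text{ on }G\times[0,T].$$

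Suppose that every fiber has a barrier. By compactness, a barrier for one fiber is also a barrier for all nearby fibers. A smooth partition of unity on $Y$ then gives a finite sum
$$H(z,t,y)=\sum_j\chi_j(y)\,h_j(z,T-t)$$
such that, for all $z$, $t$, $E$ and $y\in Y$,
$$H(z,0,y)>0,\qquad H(z,T,f(z))<0,\qquad\operatorname{tr}_E\nabla^2H+\partial_tH>0.$$
Where $\partial_tH\le0$, the Hessian has positive trace on every $m$-plane. It thus has fewer than $m$ nonpositive eigenvalues, and hence at least $k+1$ positive ones. So $(*)$ holds, and the first two inequalities contradict Proposition 1. Therefore some fiber $F_T=f^{-1}(y_T)$ has no barrier.

**Step 2: duality.** The triples $(-h(\cdot,0),\,h(\cdot,T),\,\mathcal Lh)$ form a linear space of continuous functions on the compact space $F_T\sqcup M\sqcup(G\times[0,T])$. This linear space contains no strictly positive function. By the Hahn–Banach theorem there are nonnegative measures $\nu_T,\nu_T',\sigma_T$ on the three pieces, not all zero, with
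$$\int\mathcal Lh\,d\sigma_T=\int h(\cdot,0)\,d\nu_T-\int h(\cdot,T)\,d\nu_T'\quad\text{for all smooth }h.$$
Testing with functions of $t$ alone shows that $\nu_T$ and $\nu_T'$ have the same mass, and that the time marginal of $\sigma_T$ is this mass times $dt$. So the mass is positive, and we normalize it to be $1$.

Let $T\to\infty$ along a sequence for which $y_T\to y$ and the measures $\nu_T,\sigma_T$ converge vaguely. We obtain a probability measure $\nu$ on $F=f^{-1}(y)$ and a measure $\sigma$ on $G\times[0,\infty)$ with time marginal $dt$, such that
$$\int\mathcal Lh\,d\sigma=\int h(\cdot,0)\,d\nu\quad\text{for all }h\in C_c^\infty(M\times[0,\infty)).\tag{5}$$
Let $X$ be the projection of $\operatorname{supp}\sigma$ to $M\times[0,\infty)$. Since $G$ is compact, $X$ is closed and all its slices are nonempty.

**Step 3: the maximum principle.** We prove the conclusion of (MP) at every point $(z,s)\in X\setminus(F\times\{0\})$. After subtracting a constant and a fourth-order term, we may assume that $\varphi(z,s)=0$ and that the maximum is strict. Work in a small compact neighborhood $U$ of $(z,s)$ that is disjoint from $F\times\{0\}$.

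For $\delta>0$, let $\chi$ be the smooth function that vanishes on $(-\infty,-\delta]$ and satisfies
$$\chi'(u)=\exp\Big(\frac u\delta-\frac1{u+\delta}\Big)\quad\text{for }u>-\delta.$$
Then $\chi''\ge\chi'/\delta$. The sets $X\cap U\cap\{\varphi\ge-\delta\}$ shrink to $(z,s)$ as $\delta\to0$.

Apply (5) to $\chi\circ\varphi$ times a fixed cutoff that is supported in $U$ and equals $1$ near $(z,s)$. For small $\delta$ the cutoff has no effect on $X\cap U$. Writing $P_E$ for the orthogonal projection to $E$, we get
$$
0=\int_U\big(\chi'(\varphi)\mathcal L\varphi+\chi''(\varphi)|P_E\nabla\varphi|^2\big)\,d\sigma\ \ge\ \int_U\chi'(\varphi)\Big(\mathcal L\varphi+\frac{|P_E\nabla\varphi|^2}\delta\Big)\,d\sigma.
$$
The weight $\chi'(\varphi)$ has positive integral, because $(z,s)\in X$. So some point of $\operatorname{supp}\sigma$ over $U$ satisfies $\varphi>-\delta$ and $\mathcal L\varphi+\delta^{-1}|P_E\nabla\varphi|^2\le0$. As $\delta\to0$, a subsequence of these points converges to some $(z,E,s)$. There $P_E\nabla\varphi=0$ and $\mathcal L\varphi\le0$, as required.

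Finally, $\varphi=-t$ is maximal at every point of $X_0\times\{0\}$, and $\mathcal L\varphi=1$. By what we just proved, $X_0\subset F$. ∎

## 5. Tubes around an immortal flow

Assume now that $M$ has sectional curvature at least $\kappa\in\{0,1\}$. Let $I_0=(0,\infty)$ and $I_1=(0,\pi)$. Let $\mu$ be the normalized volume of $M$, and let $X$ be an immortal flow. Put
$$d(x,t)=\operatorname{dist}(x,X_t),\qquad V(r,t)=\mu(X_t+r),\qquad V_*(r)=\operatorname*{ess\,inf}_{t>0}V(r,t).$$
Since $X$ is closed, for every $\eta>0$ we have $X_t\subset X_0+\eta$ when $t$ is small. Hence
$$\mu(X_0+r)\ge V_*(r).\tag{6}$$

For $r\in I_\kappa\cup\{0\}$ and $a\ge0$, let $J$ solve $J''+\kappa r^2J=0$ with $J(0)=a$ and $J(1)=1$. Define
$$
Q(r,a)=\int_0^1(J'^2-\kappa r^2J^2)\,d\tau=\begin{cases}(1-a)^2,&\kappa=0,\\[2pt] \dfrac r{\sin r}\big((1+a^2)\cos r-2a\big),&\kappa=1.\end{cases}
$$

The next statement is a parabolic analogue of the Heintze–Karcher comparison theorem [HK].

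**Proposition 5.** *Let $a:I_\kappa\to(0,\infty)$ be any smooth function, and put*
$$b(r)=\frac{(k-1)\,Q(r,0)+m\,Q(r,a(r))}r.$$
*Let $\Phi$ satisfy $\Phi'>0$ and $\Phi''=b\Phi'$. Then $V_*(r)$ is a concave function of $\Phi(r)$ for $r\in I_\kappa$.*

*Proof.* **Step 1: regularization in time.** For $\varepsilon>0$ let
$$u(x,t)=\min_{(z,s)\in X}\Big[\frac{\operatorname{dist}(x,z)^2}2+\frac{(t-s)^2}{2\varepsilon}\Big],\qquad D=\sqrt{2u}.$$
For a minimizer $(z,s)$ write $r=\operatorname{dist}(x,z)$. Then
$$r\le D\le d(x,t),\qquad |t-s|\le\sqrt\varepsilon\operatorname{diam}M.$$
Since $X$ is closed, it follows that
$$r\to d(x,t)\quad\text{and}\quad D\to d(x,t)\qquad\text{as }\varepsilon\to0.\tag{7}$$

The function $u$ is a minimum of uniformly semiconcave functions, so it is locally semiconcave. By Alexandrov's theorem it has a second-order expansion almost everywhere. Its distributional Laplacian in $x$ is at most its pointwise Laplacian $\Delta u$, because the singular part is nonpositive.

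**Step 2: a pointwise inequality.** Let $(x,t)$ be a point of second-order expansion with $D\in I_\kappa$ and $t>\sqrt\varepsilon\operatorname{diam}M$. Let $(z,s)$ be a minimizer, so that $s>0$. We claim that $|\nabla u|=r$ and that, for every number $a>0$,
$$\Delta u\le1+(k-1)Q(r,0)+m\,Q(r,a)+a^2\partial_tu.\tag{8}$$

Let $\gamma:[0,1]\to M$ be a minimal geodesic from $z$ to $x$, with parallel transport $P_\tau$. For small $v\in T_zM$ consider the path
$$\tau\mapsto\exp_{\gamma(\tau)}\big(J(\tau)P_\tau v\big).$$
It joins $z_v=\exp_z(av)$ to $x_v=\exp_x(P_1v)$. Its energy $\mathcal E(v)$ is a smooth function of $v$. It satisfies $\mathcal E(v)\ge\frac12\operatorname{dist}(x_v,z_v)^2$, with equality at $v=0$. The first and second variation formulas and the curvature bound give
$$d\mathcal E_0(v)=(1-a)\langle\gamma'(0),v\rangle,\qquad d^2\mathcal E_0(e,e)\le Q(r,a)\quad\text{for unit }e\perp\gamma'(0).\tag{9}$$

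First take $a=0$. Then $u(x_v,t)-\mathcal E(v)$ is maximal at $v=0$. So $\nabla u=\gamma'(1)$, and
$$\nabla^2u(e,e)\le Q(r,0)\ \text{ for unit }e\perp\gamma'(1),\qquad\nabla^2u(e,e)\le1\ \text{ for unit }e\parallel\gamma'(1).\tag{10}$$
The second bound comes from extending or shortening $\gamma$. If $r=0$, the first bound covers every direction, and $Q(0,0)=1$.

Now take $a>0$. For $\eta>0$, choose a smooth $\tilde u\le u$ near $(x,t)$ with the same value and first derivatives as $u$ at that point, and with $\nabla^2\tilde u=\nabla^2u-\eta I$ there. Define a smooth function near $(z,s)$ by
$$\varphi(z_v,s')=\tilde u(x_v,\,t+s'-s)-\mathcal E(v).$$
By the definition of $u$, we have $\varphi\le(t-s)^2/(2\varepsilon)$ on $X$ near $(z,s)$, with equality at $(z,s)$. At that point $\nabla\varphi=\gamma'(0)$ by (9), and the time derivative of $\varphi$ is $\partial_tu(x,t)$.

By (MP), there is an $m$-plane $E\perp\gamma'(0)$ with $\operatorname{tr}_E\nabla^2\varphi\le\partial_tu$. By (9),
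$$\operatorname{tr}_{P_1E}\nabla^2\tilde u\le a^2\operatorname{tr}_E\nabla^2\varphi+m\,Q(r,a)\le a^2\partial_tu+m\,Q(r,a).$$
The orthogonal complement of $P_1E$ has dimension $k$ and contains $\gamma'(1)$. Apply (10) on this complement, add the two traces, and let $\eta\to0$. This proves (8).

**Step 3: integration.** Let $\psi(\rho,t)\ge0$ be smooth with compact support in $I_\kappa\times(0,\infty)$, and put
$$\Psi(\rho,t)=\int_0^\rho a(\rho')^2\psi(\rho',t)\,d\rho'.$$
Primes on $\psi$ and $V$ will denote derivatives in the first variable.

For small $\varepsilon$, use (8) with $a=a(D)$, multiply by $\psi(D,t)/D$, and integrate against $d\mu\,dt$. Integrate the left side by parts, using Step 1, $\nabla D=\nabla u/D$ and $|\nabla u|=r$. For the last term on the right, note that
$$\int a(D)^2\psi(D,t)\,\partial_tD\,dt=-\int\Psi_t(D,t)\,dt.$$
With $\psi$ and $\Psi$ evaluated at $(D,t)$, the result is
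$$
0\le\iint\Big[\Big(\psi'-\frac\psi D\Big)\frac{r^2}{D^2}+\frac\psi D\Big(1+(k-1)Q(r,0)+mQ(r,a(D))\Big)-\Psi_t\Big]d\mu\,dt.
$$
The integrand is bounded uniformly in $\varepsilon$. By (7) and dominated convergence,
$$0\le\iint(\psi'+b\psi-\Psi_t)(d(x,t),t)\,d\mu\,dt.$$

For a smooth function $g$ with $g(0)=0$ we have $\int g(d)\,d\mu=\int_0^\infty g'(\rho)(1-V(\rho,t))\,d\rho$. Apply this with $g=\psi'+b\psi-\Psi_t$. The term containing the constant $1$ integrates to zero in $t$, and we obtain
$$\iint V\,\big(\psi''+(b\psi)'-a^2\psi_t\big)\,d\rho\,dt\le0.$$
In other words, in the sense of distributions,
$$V''-bV'+a^2\partial_tV\le0.\tag{11}$$

**Step 4: concavity.** Use $\xi=\Phi(r)$ as the variable, and fix a compact interval $[\xi_0,\xi_1]\subset\Phi(I_\kappa)$. Let $L(\xi)$ be the affine function that agrees with $V_*$ at both endpoints. We must show that $V_*\ge L$ on the interval.

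Let $\omega$ be a smooth probability density with compact support in $(0,\infty)$, and put
$$W(\xi,t)=\int V(\xi,t+s)\,\omega(s)\,ds,\qquad t\ge0.$$
Positive level sets of a distance function have measure zero, so $V$ is continuous in $\xi$. Hence $W$ and $\partial_tW$ are jointly continuous. By (11), for each $t\ge0$,
$$\partial_\xi^2W\le-\alpha\,\partial_tW\quad\text{as distributions in }\xi,\qquad\text{where }\alpha=(a/\Phi')^2.$$

Let $A$ be the maximum of $\alpha$ on $[\xi_0,\xi_1]$. For $\delta>0$ consider
$$U=W-L+\delta t+\delta A(\xi-\xi_0)(\xi_1-\xi).$$
This function is nonnegative at $\xi_0$ and $\xi_1$, and it tends to $+\infty$ as $t\to\infty$. If it were negative somewhere, it would attain its minimum at a point $(\xi,t)$ with $\xi_0<\xi<\xi_1$ and $t\ge0$. There $\partial_tU\ge0$, so $-\partial_tW\le\delta$. Consequently
$$\partial^2_\xi U(\cdot,t)\le-\alpha\,\partial_tW-2\delta A<0$$
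near $\xi$. A strictly concave function has no interior minimum, so this is a contradiction.

Thus $U\ge0$. Setting $t=0$ and letting $\delta\to0$ gives $\int V(\xi,s)\omega(s)\,ds\ge L(\xi)$ for every $\omega$. Therefore $V_*\ge L$. ∎

## 6. Proof of Theorem A

### The case $k<n$

Take $y$ and $X$ from Proposition 4. By (6), it suffices to bound $V_*$ from below. We apply Proposition 5 with $\kappa=1$ and two choices of $a$. Note that concavity already shows that $V_*$ is continuous on $(0,\pi)$.

First let $a$ be a large constant $A$. Since $m\ge1$, we have $b\le-2A$ on $[\pi/2,\pi)$. For $\pi/2<r<R<\pi$ this gives
$$\Phi(R)-\Phi(r)\le\frac{\Phi'(r)}{2A},\qquad\Phi(r)-\Phi(\pi/2)\ge(r-\pi/2)\,\Phi'(r).$$
By concavity and $V_*(\pi/2)\ge0$,
$$V_*(r)\ge\frac{\Phi(r)-\Phi(\pi/2)}{\Phi(R)-\Phi(\pi/2)}\,V_*(R).$$
The fraction tends to $1$ as $A\to\infty$, so $V_*(r)\ge V_*(R)$.

Each $X_t+R$ contains a ball of radius $R$. By the Bishop–Gromov inequality, $V_*(R)\to1$ as $R\to\pi$. Hence $V_*=1$ on $(\pi/2,\pi)$, and $V_*(\pi/2)=1$ by continuity.

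Next let $a(r)=1/\cos r$ on an arbitrary compact subinterval of $(0,\pi/2)$. There $b=(k-1)\cot r-m\tan r$. So on $(0,\pi/2)$, the function $V_*$ is concave in
$$\Phi(r)=\frac{\int_0^r\sin^{k-1}\rho\,\cos^m\rho\,d\rho}{\int_0^{\pi/2}\sin^{k-1}\rho\,\cos^m\rho\,d\rho}=\frac{\operatorname{vol}(S^{n-k}+r)}{\operatorname{vol}S^n}.$$
As a function of $\Phi\in(0,1)$, it is concave and nonnegative, and it tends to $1$ as $\Phi\to1$. Therefore $V_*\ge\Phi$, which is the required inequality. ∎

### The case $k=n$, with target $\mathbb R^n$

It suffices to find a fiber $F$ with $F+\pi/2=M$. Indeed, let $v(r)$ be the volume of an $r$-ball in $S^n$. The Bishop–Gromov inequality for compact sets says that $\operatorname{vol}(F+r)/v(r)$ is nonincreasing. So for $r\le\pi/2$,
$$\mu(F+r)\ge \frac{v(r)}{v(\pi/2)}=\frac{\operatorname{vol}(S^0+r)}{\operatorname{vol}S^n}.$$

For a nonempty closed set $Z\subset M$ let $C(Z)=\{x:\operatorname{dist}(x,Z)>\pi/2\}$. If $C(Z)$ is nonempty, then it is contractible, by the following standard argument of Grove and Shiohama [GS].

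By Toponogov's theorem, $g=-\cos\operatorname{dist}(\cdot,Z)$ satisfies $g''+g\le0$ weakly along unit speed geodesics. So $g$ is positive and strictly concave on every minimal geodesic with endpoints in $C(Z)=\{g>0\}$. It therefore has a unique maximum point $x_0$. At any other point of $C(Z)$, it increases to first order along a minimal geodesic to $x_0$. Thus $x_0$ is the only critical point of $\operatorname{dist}(\cdot,Z)$ in $C(Z)$. A gradient-like flow then pushes every compact subset of $C(Z)$ into a small ball about $x_0$, so all homotopy groups of $C(Z)$ vanish.

Suppose now that no fiber is $\pi/2$-dense. Then $\operatorname{diam}M>\pi/2$, so $M$ is homeomorphic to $S^n$ by the diameter sphere theorem [GS].

Triangulate $\mathbb R^n$ finely, and let $P$ be the union of the closed $n$-simplices that meet $f(M)$. For a simplex $\tau$ of $P$ put $C_\tau=C(f^{-1}(\operatorname{st}\tau))$, where $\operatorname{st}\tau$ is its closed star in $P$. By compactness, every $C_\tau$ is nonempty if the triangulation is fine enough. Also $C_{\tau'}\subset C_\tau$ whenever $\tau'\subset\tau$. Since these sets are contractible, induction over skeleta gives a continuous $s:P\to M$ with $s(\tau)\subset C_\tau$ for all $\tau$.

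The map $s\circ f$ moves every point by more than $\pi/2$. On the other hand, $H_n(P)=0$, so $s\circ f$ is a self-map of a sphere of degree zero. It therefore has a fixed point, which is a contradiction. ∎

## 7. Proof of Theorem C

As in [AK], we lift the problem to a closed manifold lying over the body. We then combine concavity with concentration of measure, as E. Milman [Mi] did in codimension one.

**Proposition 6.** *Let $K\subset\mathbb R^n$ be a convex body with uniform probability measure $\mu_K$, and let $k\le n$. Suppose that $\rho>0$ satisfies*
$$\mu_K(Z)\ge2^{-k-4}\ \Longrightarrow\ \mu_K(Z+\rho)\ge\tfrac12\qquad\text{for all closed }Z\subset K.\tag{12}$$
*Then every continuous $f:K\to Y$ has a fiber $F$ with*
$$\mu_K(F+r)\ge\frac18\Big(\frac r{3\rho}\Big)^k\qquad\text{for }0<r\le3\rho.$$

*Proof.* Choose smooth strictly convex bodies in $K\times[-1/j,1/j]\subset\mathbb R^{n+1}$ that are symmetric in the last coordinate and converge to $K\times\{0\}$ as $j\to\infty$. Their boundaries $M_j$ are closed $n$-manifolds of nonnegative sectional curvature. Let $p:M_j\to K$ be the projection, which is $1$-Lipschitz.

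Each $M_j$ consists of two congruent halves, the graphs of a concave function and of its negative. We use two facts about them.

1. Two points $x,x'$ in the same half have intrinsic distance at most $|p(x)-p(x')|+2/j$. To see this, lift the segment between their projections.
2. The normalized area of each half pushes forward to a measure that converges to $\mu_K$ in total variation. Indeed, the unnormalized push-forward dominates Lebesgue measure on $p(M_j)$. Its total mass tends to $\operatorname{vol}K$, by the continuity of surface area on compact convex sets.

Apply Proposition 4 to $f\circ p$, obtaining $y_j$ and a flow $X$ in $M_j$. Apply Proposition 5 with $\kappa=0$ and $a=1$, so that $b=(k-1)/r$. Then $V_*$ is a nonnegative concave function of $r^k$. In particular it is continuous, and
$$V_*(r)\ge(r/R)^k\,V_*(R)\qquad\text{for }0<r\le R.\tag{13}$$

We claim that $V_*(3\rho)\ge1/8$ for large $j$. Suppose not. Since $V_*=1$ for large radii, there is $R>3\rho$ with $V_*(R)=1/8$. By (13), for almost every $t$ the set $X_t+R/2$ occupies a fraction at least $2^{-k-3}$ of one of the two halves. Let $Z$ be the projection of that part.

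By fact 2, $\mu_K(Z)\ge2^{-k-4}$, so $\mu_K(Z+\rho)\ge1/2$. By fact 2 again, the points of the same half lying over $Z+\rho$ make up at least $1/6$ of $M_j$. By fact 1, they lie within distance $R/2+\rho+2/j<R$ of $X_t$. Hence $V_*(R)\ge1/6$, a contradiction. This proves the claim.

Combining the claim with (6), (13) and fact 2 gives
$$\mu_K(f^{-1}(y_j)+r)\ge\frac18\Big(\frac r{3\rho}\Big)^k-o(1)\qquad\text{for }0<r\le3\rho.$$
Pass to a subsequence with $y_j\to y$. For every $\eta>0$ we have $f^{-1}(y_j)\subset f^{-1}(y)+\eta$ when $j$ is large. Letting $j\to\infty$ and then $\eta\to0$ finishes the proof. ∎

*Proof of Theorem C.* By the solution of the slicing problem [KL], the covariance matrix of an isotropic body $K$ is at most a universal constant times the identity. The KLS theorem [BKL, Theorem 1.1], in its concentration form, then gives
$$\mu_K\{|g-\mathbb Eg|\ge t\}\le2e^{-ct}$$
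for every $1$-Lipschitz $g:K\to\mathbb R$.

Take $g=\operatorname{dist}(\cdot,Z)$ with $\mu_K(Z)\ge2^{-k-4}$. The lower tail gives $\mathbb Eg\le C'k$. The upper tail then gives (12) with $\rho=C''k$. Proposition 6 yields the bound for tubes. The bound for Minkowski content follows from $v_k\le(2\pi e/k)^{k/2}$. ∎

**Remark.** If $\mu_K$ satisfies a logarithmic Sobolev inequality with constant $\alpha^2$, then Gaussian concentration gives (12) with $\rho=C\alpha\sqrt k$. For $K$ of volume one, Proposition 6 then gives $\underline{\mathcal M}_{n-k}(F)\ge(c/\alpha)^k$. The preprint [O] proves such an inequality with $\alpha$ at most a universal multiple of the subgaussian constant of the linear functionals on $K$. Together with that result, Proposition 6 answers Klartag's question for bodies with bounded subgaussian constant.
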